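\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\rs}{\operatorname{rs}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{Nearly Optimal Broadcast Protocols for Triangle Detection Based on the Ruzsa--Szemer\'edi Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Triangle detection is a basic test of what a network can compute with limited bandwidth. When the $n$ vertices communicate by broadcast, the known lower bound is proportional to the Ruzsa--Szemer\'edi function $\rs(n)=o(n^2)$, while the known upper bound is the trivial $O(n^2)$ bits. In this paper we give protocols showing that the lower bound is essentially the truth. The deterministic and zero-error bit complexities, and the zero-error round complexity, are determined up to factors polynomial in $\log(n^2/\rs(n))$. The deterministic round complexity is determined up to a factor $(n^2/\rs(n))^{o(1)}$. In particular, triangles can be detected deterministically in $o(n/\log n)$ rounds of the broadcast congested clique, which is impossible for every larger fixed clique or odd cycle.
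\end{abstract}

\section{Introduction}

Finding small subgraphs is among the most studied tasks in distributed computing \cite{survey}. Such tasks are local, so their cost comes entirely from limits on bandwidth. The simplest setting in which to measure this cost is one where every message is heard by everybody.

Consider a graph $G$ on $\{1,\dots,n\}$ with one player for each vertex. Player $u$ knows its neighborhood $N(u)$, and the players must all learn whether $G$ contains a triangle. In the \emph{broadcast congested clique}, each player broadcasts $b$ bits per round and we count rounds. The standard choice is $b=\Theta(\log n)$. In the \emph{blackboard} model, the players speak in an order determined by the transcript and we count bits. Local computation is free in both models.

Drucker, Kuhn and Oshman \cite{dko} related the broadcast complexity of cliques and cycles to their Tur\'an numbers. The triangle was the case that they left undetermined. Their lower bound for it comes from \emph{locally linear} graphs, in which every edge lies in exactly one triangle. Let $\rs(n)$ be the largest number of triangles in such a graph on $n$ vertices, and put
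\begin{equation}
\rho=\rho(n)=\frac{\rs(n)}{n^2},\qquad \lambda=\log_2\frac1\rho .
\end{equation}
The deterministic lower bound is $\Omega(\rho n/b)$ rounds. To our knowledge, no protocol has improved on the $O(n/b)$ rounds needed to broadcast the whole graph. The gap $1/\rho$ tends to infinity and may be as large as $2^{\Theta(\sqrt{\log n})}$.

In this paper we close the gap from above, up to factors $(1/\rho)^{o(1)}$, whatever the true order of $\rs(n)$ may be. Specifically: (1) we give a zero-error protocol with $O(\rho\lambda^3n/b)$ expected rounds; (2) we give a deterministic protocol that uses $O(\rho\lambda^{12}n^2)$ bits; (3) we schedule that protocol in $\rho^{1-o(1)}n/b$ rounds; (4) we deduce an unconditional bound of $o(n/b)$ rounds. The round bounds are stated for $1\le b\le\sqrt n$.

\subsection{Related work}

Our results touch on distributed triangle detection, on algorithms governed by Ruzsa--Szemer\'edi graphs, and on the sampling and container methods.

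For a fixed graph $H$, the protocol of \cite{dko} detects $H$ in $O(\mathrm{ex}(n,H)\log n/(nb))$ rounds, where $\mathrm{ex}$ is the Tur\'an number. The same paper proves a lower bound of $\Omega(\mathrm{ex}(n,H)/(nb))$ for cliques and cycles on at least four vertices. For triangles it gives a reduction from three-party number-on-forehead disjointness, whose deterministic complexity is linear by a theorem of Rao and Yehudayoff \cite{ry}. Crescenzi, Fraigniaud and Paz \cite{cfp} noted that the resulting bound also holds nondeterministically. Point-to-point messages change the problem considerably. With them, $O(n^{0.158})$ rounds suffice in the congested clique \cite{algebraic}. In CONGEST the upper bound is $\tilde O(n^{1/3})$ \cite{cpsz}, and the lower bound was recently raised from $\Omega(\log\log n)$ \cite{as} to $\Omega(\log n/\log\log n)$ \cite{dw}.

Ruzsa--Szemer\'edi graphs appear in both the upper and the lower bounds for one-way approximate matching \cite{gkk}, and an ordered variant controls algorithms for dynamic matching \cite{bg}. Regularity and removal lemmas give small savings over trivial bounds for streaming matching \cite{abkl} and for Boolean matrix multiplication \cite{bw}. We share with \cite{gkk,bg} the idea of turning slow progress of an algorithm into a dense extremal graph. Here the graph must be locally linear, with almost no loss in density, and the work must be spread evenly over the players.

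The analysis of our zero-error protocol uses the leave-one-out argument behind Clarkson's algorithm and the sampling lemma \cite{clarkson,gw}. The deterministic protocol adapts the container algorithms of Kleitman and Winston \cite{kw}, Balogh, Morris and Samotij \cite{bms}, and Saxton and Thomason \cite{st}. These describe an independent set approximately by a small fingerprint. We add two things to that method: a bound on the fingerprints in terms of $\rs$, and a way to find them in parallel with a small load on every vertex.

Section II recalls the lower bound and the facts about $\rho$ that we need. Section III presents the zero-error protocol and Section IV the deterministic one. Section V compares the bounds, and Section VI concludes. The proofs of the theorems are in the appendices.

\section{The Ruzsa--Szemer\'edi Function}

Throughout, $n$ is sufficiently large, logarithms are to base two, and implied constants are absolute. A \emph{zero-error} protocol uses private coins and always answers correctly. Its cost is the largest expected cost over all inputs.

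Theorem \ref{thm:lower} is the benchmark for our protocols. It combines results of \cite{dko,ry,cfp} and is not new. Since it is usually quoted with Behrend's estimate in place of $\rs(n)$, Appendix A repeats the reduction.

\vspace{0.2cm}
\begin{theorem}\label{thm:lower}
Every deterministic or zero-error protocol for triangle detection uses $\Omega(\rho n^2)$ bits on a blackboard, and hence $\Omega(\rho n/b)$ rounds in the broadcast congested clique.
\end{theorem}
\vspace{0.2cm}

\subsection{Properties of $\rho$}

The function $\rs$ is nondecreasing and has the following properties.
\begin{enumerate}
\item $2^{-O(\sqrt{\log n})}\le\rho(n)\le 2^{-\Omega(\log^* n)}$.
\item $\rs(m)/m\le 2\rs(n)/n$ for $m\le n$.
\item $\rs(6n)=O(\rs(n))$.
\item $\rho(m)\le 2^{O(\sqrt{\log(2n/m)})}\rho(n)$ for $3\le m\le n$.
\end{enumerate}

The lower bound in Property 1 is the construction of Ruzsa and Szemer\'edi \cite{rsz} from Behrend's sets \cite{behrend}. They also proved that $\rho\to0$, and the stated rate is due to Fox \cite{fox}. In particular, $\rho^{-O(1)}=n^{o(1)}$.

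Property 2 follows by taking $\lfloor n/m\rfloor$ disjoint copies of an extremal graph. For Property 3, keep the triangles that lie inside a random set of $n$ of the $6n$ vertices.

For Property 4, note that the tensor product of two locally linear graphs is locally linear, because adjacent vertices have exactly one common neighbor in each coordinate. Hence $\rs(mr)\ge\rs(m)\rs(r)$. If $r=\lfloor n/m\rfloor\ge3$, then $\rho(n)\ge\rho(m)\rho(r)/4$, and we apply Property 1 to $r$. If $r<3$, monotonicity gives $\rho(n)\ge\rho(m)/9$.

We will also use the largest density at nearby scales,
\begin{equation}\label{eq:sigma}
\sigma=\max_{\rho n\le m\le n}\rho(m).
\end{equation}
Property 4 gives $\rho\le\sigma\le 2^{O(\sqrt\lambda)}\rho$. By Property 3, $\rs(m)=O(\sigma m^2)$ whenever $\rho n\le m\le 6n$.

\section{Bounds for Zero-Error Protocols}

If an edge of some triangle becomes public, the opposite vertex sees that triangle. Both of our protocols therefore publish a small set of edges that meets a triangle whenever $G$ has one. They end with the same \emph{final test}: each vertex $w$ broadcasts one bit saying whether a published edge has both ends in $N(w)$.

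Say that $u$ \emph{publishes} a neighbor $v$ when it announces the edge $uv$, and let $F_u$ be the set of neighbors that $u$ has published so far. A pair $\{v,w\}$ is \emph{covered} if $\{v,w\}\subseteq F_z$ for some $z$. A covered pair needs no further attention, since if it is an edge then the final test finds the triangle $zvw$.

The protocol keeps a public set $A$ of active vertices. For $u\in A$, define the set of \emph{open pairs}
\begin{equation}
P_u=\bigl\{\text{uncovered pairs in }(N(u)\cap A)\setminus F_u\bigr\},
\end{equation}
and let $e_u=|P_u|$. Player $u$ can compute $P_u$, and this set only shrinks. Algorithm \ref{alg:zero} uses the sample size
\begin{equation}
k=\lceil 8\rs(3n)/n\rceil=\Theta(\rho n).
\end{equation}

\begin{algorithm}[t]
\caption{Zero-error triangle detection}
\label{alg:zero}
\begin{algorithmic}[1]
\State $A\gets\{1,\dots,n\}$
\Repeat
\State Each $u$ publishes a uniformly random subset of $N(u)$ of size $\min\{k,|N(u)|\}$.
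\State Each $u$ announces $e_u$.
\Until{$\sum_u e_u\le 2n^4/k^2$}
\While{$|A|>k$}
\State Simultaneously, each $u\in A$ with $e_u>k$ draws $k$ independent uniform pairs from $P_u$, and each other $u\in A$ takes all of $P_u$.
\State Each $u\in A$ publishes the ends of these pairs.
\State The vertices $u\in A$ that now have $e_u=0$ say so and leave $A$.
\EndWhile
\State Each vertex publishes all its neighbors in $A$.
\State Run the final test.
\end{algorithmic}
\end{algorithm}

Theorem \ref{thm:zero}, proved in Appendix B, bounds the cost of this algorithm.

\vspace{0.2cm}
\begin{theorem}\label{thm:zero}
Algorithm \ref{alg:zero} is always correct. On every input it runs in $O(\lambda^2)$ expected steps, in each of which a player broadcasts $O(\rho\lambda n)$ bits. For $b\le\sqrt n$ it takes $O(\rho\lambda^3n/b)$ expected rounds. On a blackboard it uses $O(\rho\lambda^2n^2)$ expected bits.
\end{theorem}
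\vspace{0.2cm}

The function $\rs$ enters through one count. The samples that are not made redundant by other samples form the triangles of a locally linear graph, so there are few of them. By exchangeability, their expected number bounds the fraction of open pairs that survive an iteration.

\section{Bounds for Deterministic Protocols}

Without randomness, a player cannot tell which of its open pairs matter to the others. We compensate by keeping a public list of the triangles that are still possible.

Take three copies of the vertex set, and let each player act for its three copies. From now on a \emph{pair} consists of two vertices from different copies, and a \emph{triple} has one vertex from each copy. A pair is \emph{present} if the original vertices are adjacent in $G$, and \emph{absent} otherwise. Thus $G$ has a triangle if and only if some triple has three present pairs.

Initially all pairs are \emph{live}. A pair may be \emph{discarded} if
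\begin{enumerate}
\item[(a)] it has been published as present;
\item[(b)] it is publicly known to be absent; or
\item[(c)] it forms a triple with two published pairs.
\end{enumerate}
If a triangle contains a discarded pair, then some triangle contains a published pair. Call a triple live if its three pairs are live. Once no live triple remains, the final test gives the right answer.

Name the three copies $U,V,W$ in any order. Call $VW$ side 1, $UV$ side 2, and $UW$ side 3. For positive integers $\Delta_1,\Delta_2,\Delta_3$, give each pair on side $i$ the \emph{weight} $\Delta_i$, and set
\begin{equation}\label{eq:p}
p=\min\left\{\frac1{\Delta_1},\frac1{\Delta_2},\frac1{\Delta_3},
\frac1{\sqrt{\Delta_1\Delta_2\Delta_3}}\right\}.
\end{equation}
The \emph{pairs of} a family $\cS$ of triples are those that lie in at least one member. For $0<\varepsilon\le1$, the family is \emph{$\varepsilon$-regular} if each of its pairs on side $i$ lies in at least $\varepsilon\Delta_i$ and at most $\Delta_i$ members. Write $t_x$ for the number of members containing the vertex $x$.

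Theorem \ref{thm:elim} is our parallel container step. Appendix C contains its proof.

\vspace{0.2cm}
\begin{theorem}\label{thm:elim}
Let $\cS$ be a public $\varepsilon$-regular family of live triples. Let public budgets $k_x\ge pt_x$ be given for $x\in U\cup V$, and suppose that all $\Delta_i$ and all $n/k_x$ are at most $\rho^{-15}$. There is a deterministic procedure that discards pairs of $\cS$ of total weight at least $|\cS|/16$. It has $\rho^{-O(1)}$ steps, and only $U\cup V$ speaks. In step $j$, vertex $x$ broadcasts at most $\gamma_jk_x$ bits, where
\begin{equation*}
\sum_j\gamma_j=O(\lambda^2/\varepsilon^2).
\end{equation*}
\end{theorem}
\vspace{0.2cm}

The rate $p$ has a second role. If the live triples of one degree class are sampled at rate about $p$, then a few deletions leave a locally linear graph. The total budget is therefore bounded in terms of $\rs$. Iterating Theorem \ref{thm:elim}, as we do in Appendix D, gives the main deterministic result.

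\vspace{0.2cm}
\begin{theorem}\label{thm:det}
There is a deterministic protocol for triangle detection that uses $O(\rho\lambda^{12}n^2)$ bits on a blackboard. For $b\le\sqrt n$, it runs in
\begin{equation*}
O\!\left(\frac{\sigma\lambda^{12}n}{b}\right)\le 2^{O(\sqrt\lambda)}\,\frac{\rho n}{b}
\end{equation*}
rounds of the broadcast congested clique.
\end{theorem}
\vspace{0.2cm}

The round bound involves $\sigma$ because many triples may have two vertices in one small set. The load on that set is then controlled by the density $\rho(m)$ at a smaller scale $m$.

\section{Comparison of the Bounds and Consequences}

Table \ref{tab:bounds} collects the results. Since $\lambda=O(\sqrt{\log n})$, the zero-error round complexity is determined within a factor $O(\log^{3/2}n)$, and the deterministic bit complexity within a factor $O(\log^6n)$.

\begin{table}[t]
\caption{Complexity of triangle detection by broadcast, up to constant factors, for $b\le\sqrt n$}
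\label{tab:bounds}
\centering
\setlength{\tabcolsep}{3.5pt}
\begin{tabular}{lccc}
\hline\hline
 & Lower & Previous upper & New upper\\
\hline
Zero-error bits & $\rho n^2$ & $n^2$ & $\rho\lambda^2n^2$\\
Deterministic bits & $\rho n^2$ & $n^2$ & $\rho\lambda^{12}n^2$\\
Zero-error rounds & $\rho n/b$ & $n/b$ & $\rho\lambda^3n/b$\\
Deterministic rounds & $\rho n/b$ & $n/b$ & $\rho\,2^{O(\sqrt\lambda)}n/b$\\
\hline
\end{tabular}
\end{table}

\subsection{An unconditional speedup}

By Property 1, the deterministic protocol takes
\begin{equation}
\frac{n}{2^{\Omega(\log^*n)}\log n}=o\!\left(\frac n{\log n}\right)
\end{equation}
rounds at the standard bandwidth. Every fixed clique or odd cycle on at least four vertices needs $\Omega(n/\log n)$ rounds \cite{dko}. Thus the triangle is the only cycle, and the only clique on at least three vertices, for which the Tur\'an-type lower bound $\Omega(\mathrm{ex}(n,H)/(nb))$ fails.

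\subsection{Equivalence with the extremal problem}

If $R(n)$ is the deterministic round complexity, Theorems \ref{thm:lower} and \ref{thm:det} give
\begin{equation}
\log\frac{n}{b\,R(n)}=(1+o(1))\log\frac{n^2}{\rs(n)}.
\end{equation}
It was known that a fast protocol would yield an upper bound on $\rs(n)$. We now have the converse. Every upper bound on $\rs(n)$ yields a protocol, and a substantially stronger lower bound on $R(n)$, however it is proved, yields denser locally linear graphs.

The bounds on bits also hold when three players each see two sides of a tripartite graph with parts of size $n$. The reduction in Appendix A applies to this setting, and each of the three players can simulate the vertices of one part.

\section{Conclusion}

We showed that the Ruzsa--Szemer\'edi function governs the deterministic and zero-error complexity of triangle detection by broadcast. Locally linear graphs were the known source of hard instances, and our protocols show that no other instances are much harder.

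The results do not determine $\rs(n)$ itself, and they leave the lower-order factors shown in Table \ref{tab:bounds}. We have not optimized the powers of $\lambda$. It would be interesting to know whether they can be removed, and whether $\sigma$ can be replaced by $\rho$ in the deterministic round bound. Our upper bounds also apply to protocols that may err, but we claim optimality only for those that never do.

\appendices

\section{Proof of Theorem \ref{thm:lower}}

A \emph{cylinder intersection} is a set of inputs $(X_1,X_2,X_3)$ defined by three conditions, the $i$th of which does not depend on $X_i$. We use the following form of the theorem of \cite{ry}; for its nondeterministic reading see \cite[Proposition 5]{cfp}. If the set of all $X_1,X_2,X_3\subseteq\{1,\dots,m\}$ with $X_1\cap X_2\cap X_3=\emptyset$ is a union of cylinder intersections, then there are $2^{\Omega(m)}$ of them.

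Color the vertices of an extremal locally linear graph at random with three colors, and keep the triangles that receive all three. Some coloring leaves a tripartite locally linear graph with $m\ge\frac29\rs(n)$ triangles. Given $X_1,X_2,X_3$, keep the edge on side $i$ of triangle $j$ exactly when $j\in X_i$. The resulting graph is triangle-free if and only if $X_1\cap X_2\cap X_3=\emptyset$.

Each neighborhood depends on only two of the sets. Hence the inputs on which a given transcript has positive probability form a cylinder intersection. Suppose the protocol never errs and has expected cost at most $C$. Then every triangle-free input has a possible transcript of length at most $C$, and no input with a triangle shares it. Thus $2^{C+1}\ge2^{\Omega(m)}$. A round of the clique costs $nb$ bits, which gives the second claim. \hfill$\blacksquare$

\section{Proof of Theorem \ref{thm:zero}}

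\emph{Correctness.} The final test never reports a false triangle. Suppose $G$ has a triangle. If one of its vertices is active at the end, then line 11 publishes one of its edges. Otherwise, let $u$ be one of its vertices that leaves $A$ earliest, and let $v,w$ be the other two. Both are active when $u$ finds that $e_u=0$. So either one of them is in $F_u$, or $\{v,w\}$ is covered. In both cases a triangle has a published edge.

\emph{The first loop.} In one pass, a pair is covered by each of its common neighbors independently with probability at least $q=k^2/(2n^2)$. A pair with $c$ common neighbors therefore contributes at most $c(1-q)^c\le1/q$ to $\E\sum_ue_u$. Summing over pairs gives $\E\sum_ue_u\le n^4/k^2$. By Markov's inequality, each pass ends the loop with probability at least $1/2$.

\emph{The second loop.} Condition on the state at the start of an iteration, and put $a=|A|$. Let $e'_u$ be the number of open pairs of $u$ just after line 8.

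\vspace{0.1cm}
\begin{lemma}\label{lem:loo}
The surviving fractions satisfy
\begin{equation*}
\sum_{u\in A:\,e_u>k}\E\left[\frac{e'_u}{e_u}\right]\le\frac{\rs(3a)}k\le\frac a4 .
\end{equation*}
\end{lemma}

\begin{IEEEproof}
Consider only the vertices with $e_u>k$ and their random samples. Call a sample $\{v,w\}$ of $u$ \emph{fresh} if
\begin{enumerate}
\item[(i)] no other sample of $u$ contains $v$ or $w$, and
\item[(ii)] no $z\ne u$ has both $v$ and $w$ among the ends of its samples.
\end{enumerate}
Fix one of the $k$ draws of $u$. The other draws of all the players determine the set of pairs in $P_u$ that would be fresh if drawn there. This set contains every pair of $P_u$ that is open after line 8. The fixed draw is uniform and independent of the others, so it is fresh with probability at least $\E[e'_u/e_u]$.

Now build a tripartite graph on three copies of $A$. For each fresh sample $\{v,w\}$ of $u$, with $v<w$, insert the triangle $(u,v,w)$. Let $(z,v,w)$ be any triangle of this graph. Its edge $vw$ comes from a fresh sample of some $u$. Its other two edges show that $v$ and $w$ are ends of samples of $z$, so $z=u$ by (ii). Thus every triangle is an inserted one.

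By (i) and (ii), distinct fresh samples give edge-disjoint triangles. The graph is therefore locally linear, and there are at most $\rs(3a)$ fresh samples. Taking expectations proves the first inequality. For the second, Property 2 gives $\rs(3a)\le2a\rs(3n)/n\le ak/4$.
\end{IEEEproof}
\vspace{0.1cm}

Define $\Phi=\sum_{u\in A}\phi(e_u)$, where
\begin{equation*}
\phi(e)=\begin{cases}1,& e\le k,\\ 2+\log(e/k),& e>k.\end{cases}
\end{equation*}
No term of $\Phi$ ever increases. A vertex with $e_u\le k$ leaves $A$ in this iteration, so its term drops by one. The term of any other vertex drops by at least one unless $e'_u>e_u/2$. By Lemma \ref{lem:loo} and Markov's inequality, the expected number of such exceptions is at most $a/2$. Hence the next value $\Phi'$ satisfies
\begin{equation}\label{eq:drift}
\E[\Phi']\le\Phi-a/2 .
\end{equation}

During this loop $a>k$ and $\sum_{u\in A}e_u\le2n^4/k^2$. Since $\phi(e)\le2+\log(1+e/k)$, concavity gives $\Phi\le aL$, where
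\begin{equation*}
L=2+\log(1+2n^4/k^4)=O(\lambda).
\end{equation*}
Thus $\E[\Phi']\le(1-\frac1{2L})\Phi$. Initially $\Phi\le nL$, and an iteration starts only if $\Phi>k$. The probability of more than $j$ iterations is therefore at most $(nL/k)e^{-j/(2L)}$. The expected number of iterations is $O(L\log(nL/k))=O(\lambda^2)$.

\emph{Message lengths.} A set of at most $2k$ vertices is encoded in $O(k\log(n/k))=O(\rho\lambda n)$ bits, and no message is longer than this. The bounds on steps and rounds follow.

On a blackboard, only active vertices speak in the second loop. By (\ref{eq:drift}), the expected sum of $a$ over all iterations is at most $2nL$. The expected total is therefore $O(\rho\lambda^2n^2)$ bits. \hfill$\blacksquare$

\section{Proof of Theorem \ref{thm:elim}}

In this appendix all pairs and triples are those of $\cS$. Put $S=|\cS|$. By regularity, side $i$ has at most $S/(\varepsilon\Delta_i)$ pairs. The number of these at a vertex $x\in U\cup V$ is at most
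\begin{equation}\label{eq:local}
\frac{t_x}{\varepsilon\Delta_i}\le\frac{k_x}{\varepsilon p\Delta_i}.
\end{equation}

Suppose first that $p=1/\Delta_i$ for some $i$. Every pair on side $i$ has an end in $U\cup V$, which reports its status with one bit. By (\ref{eq:local}), vertex $x$ sends at most $k_x/\varepsilon$ bits. All pairs on side $i$ are discarded, and their weight is at least $S$.

We may now assume that $p^2\Delta_1\Delta_2\Delta_3=1$. Put $\tau=p\Delta_1$ and
\begin{equation*}
\theta_2=\tau\Delta_2=\frac1{p\Delta_3}\ge1,\qquad
\theta_3=\tau\Delta_3=\frac1{p\Delta_2}\ge1 .
\end{equation*}

\emph{Marking triples.} We will mark some triples whose side-1 pair is published. We use the following terms.
\begin{itemize}
\item A pair on side $i\in\{2,3\}$ is \emph{full} if it lies in at least $\theta_i$ marked triples.
\item A triple is \emph{available} if it has no full pair and its side-1 pair has not been processed.
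\item A side-1 pair is \emph{useful} if it lies in at least $\varepsilon\Delta_1/4$ available triples.
\item To \emph{process} a present useful pair $vw$, its end $v\in V$ publishes it, and all its available triples are marked.
\end{itemize}
Usefulness is public and can only be lost. Processing one pair adds at most one mark to each pair on sides 2 and 3, and adds none to a full pair. Hence a pair on side $i\in\{2,3\}$ lies in at most $2\theta_i$ marked triples.

By (\ref{eq:local}) for side 2, at most $2\Delta_1k_v/\varepsilon$ marked triples contain $v\in V$. So, in any order of processing, $v$ processes at most
\begin{equation}\label{eq:mv}
m_v=8k_v/\varepsilon^2
\end{equation}
pairs.

\emph{Processing in parallel.} Call a useful pair a \emph{candidate} if it is not publicly known to be absent. We process pairs in sweeps until there are no candidates.

Two side-1 pairs \emph{interfere} if they lie in triples that share a pair on side 2 or 3. Each pair interferes with at most $B/2$ others, where
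\begin{equation*}
B=2\Delta_1(\Delta_2+\Delta_3)=\rho^{-O(1)}.
\end{equation*}
Pairs that do not interfere can be processed simultaneously, with the same result as processing them one at a time.

At the start of a sweep, let $c_v$ be the number of candidates at $v$, and put $\bar c_v=\max\{c_v,m_v\}$. We claim that the candidates can be colored with $B$ colors so that interfering pairs get different colors, and each color appears at most $4\bar c_v/B$ times at each $v\in V$.

To see this, color them in turn, each time choosing uniformly among the at least $B/2$ permitted colors. The count of one color at $v$ is stochastically dominated by a binomial variable with parameters $c_v$ and $2/B$. By Chernoff's bound, it exceeds $4\bar c_v/B$ with probability at most $\exp(-2\bar c_v/(3B))$. Since $\bar c_v/B\ge n^{1-o(1)}$, a union bound proves the claim. The candidates are public, so all players can use the first such coloring in a fixed order.

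A sweep has one step for each color. In that step, each $v$ processes its present, currently useful candidates of that color, up to a quota of $q_v=\lceil8m_v/B\rceil$. If $v$ does not fill its quota, everybody learns that its other useful pairs of that color are absent. No candidate of that color then remains at $v$.

By (\ref{eq:mv}), $v$ fills its quota for at most $B/8$ colors. At most $\bar c_v/2$ candidates therefore remain at $v$ after the sweep. If $c_v\le m_v$, then no color has enough candidates to fill the quota, and none remain. Initially $c_v\le n\le\rho^{-15}m_v$, so $O(\lambda)$ sweeps remove all candidates.

A message is a subset of $W$ of size at most $q_v$. Since $n/q_v\le\rho^{-O(1)}$, it takes $O(\lambda q_v)=O(\lambda k_v/(\varepsilon^2B))$ bits. There are $O(\lambda B)$ steps, so they contribute $O(\lambda^2/\varepsilon^2)$ to $\sum_j\gamma_j$.

Let $D_1$ consist of the processed pairs and the pairs that are still useful. We discard $D_1$ by rules (a) and (b).

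\emph{Using the marks.} Each $u\in U$ now works alone. While it has a present pair $uv$ lying in at least $\varepsilon\theta_2/8$ marked triples whose side-3 pair is live, it selects $uv$ and discards all those side-3 pairs. These pairs all contain $u$, so different vertices of $U$ do not affect one another.

By (\ref{eq:local}), $u$ has at most $k_u\theta_2/\varepsilon$ pairs on side 3. It therefore selects at most $8k_u/\varepsilon^2$ pairs. It publishes them in one message of $O(\lambda k_u/\varepsilon^2)$ bits.

Let $D_3$ be the set of discarded side-3 pairs. It consists of the side-3 pairs of all marked triples through a selected pair. So $D_3$ is public, and discarding it is justified by rule (c).

Let $D_2$ be the set of side-2 pairs that still lie in at least $\varepsilon\theta_2/8$ marked triples avoiding $D_3$. These pairs are absent, because their ends in $U$ have stopped selecting. We discard $D_2$ by rule (b).

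\emph{Progress.} If $\Delta_1|D_1|\ge S/4$, we are done. Otherwise, fewer than $S/4$ triples have their side-1 pair in $D_1$. Of the other triples, at most
\begin{equation*}
\frac{\varepsilon\Delta_1}4\cdot\frac S{\varepsilon\Delta_1}=\frac S4
\end{equation*}
are available when the sweeps end. So at least $S/2$ triples contain a full pair. For some $i\in\{2,3\}$, side $i$ then has at least $S/(4\Delta_i)$ full pairs. It follows that at least $\theta_iS/(4\Delta_i)=\tau S/4$ triples are marked.

By the definition of $D_2$, the number of marked triples avoiding $D_2\cup D_3$ is at most
\begin{equation*}
\frac{\varepsilon\theta_2}8\cdot\frac S{\varepsilon\Delta_2}=\frac{\tau S}8 .
\end{equation*}
Hence $2\theta_2|D_2|+2\theta_3|D_3|\ge\tau S/8$. Dividing by $2\tau$ gives $\Delta_2|D_2|+\Delta_3|D_3|\ge S/16$. \hfill$\blacksquare$

\section{Proof of Theorem \ref{thm:det}}

We begin with three lemmas. In each, $\cT$ is a family of triples in which every pair on side $i$ lies in at most $\Delta_i$ members, and $p$ is given by (\ref{eq:p}). We call $\cT$ \emph{closed} if it contains every triple whose three pairs are pairs of $\cT$. The first two lemmas use standard cleaning and deletion arguments.

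\vspace{0.1cm}
\begin{lemma}\label{lem:clean}
If the pairs of $\cT$ have total weight at most $M$ and $|\cT|\ge2\varepsilon M$, then $\cT$ has an $\varepsilon$-regular subfamily of size at least $|\cT|/2$.
\end{lemma}

\begin{IEEEproof}
While some pair on side $i$ lies in at least one but fewer than $\varepsilon\Delta_i$ members, remove those members. Each pair is used at most once, so at most $\varepsilon M$ members are removed.
\end{IEEEproof}

\vspace{0.1cm}
\begin{lemma}\label{lem:sample}
If $\cT$ is closed, then a set of $m$ vertices contains at most $8\rs(m)/p$ members of $\cT$.
\end{lemma}

\begin{IEEEproof}
Suppose the set contains $t$ members. Keep each of them independently with probability $s=p/4$. There are two kinds of bad configuration.

The first consists of two kept triples that share a pair. Their expected number is at most $\frac12t(\Delta_1+\Delta_2+\Delta_3)s^2\le\frac38st$. The second consists of one of the $t$ members together with three distinct kept triples, one through each of its pairs. Their expected number is at most $t\Delta_1\Delta_2\Delta_3s^3\le\frac1{16}st$.

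Delete one kept triple from each bad configuration. For some outcome at least $st/2=pt/8$ triples remain, and no two share a pair. Consider the graph formed by their pairs. Since $\cT$ is closed, every triangle of this graph is one of the $t$ members. Its pairs cannot come from three distinct remaining triples. So two of them come from the same triple, and the triangle is that triple. The graph is locally linear, which gives $pt/8\le\rs(m)$.
\end{IEEEproof}

\vspace{0.1cm}
\begin{lemma}\label{lem:load}
There is an absolute constant $C$ with the following property. Let $\cT$ be closed, and call a vertex \emph{heavy} if it lies in more than $C\sigma n/p$ members. Then at most half of the members have two or more heavy vertices.
\end{lemma}

\begin{IEEEproof}
Let $H$ be any set of $h$ vertices, and let $t$ be the number of members with at least two vertices in $H$. We first show that
\begin{equation}\label{eq:two}
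pt\le C'\sigma nh
\end{equation}
for an absolute constant $C'$.

If $h\le\rho n$, then $pt\le h^2\le\sigma nh$, because a pair lies in at most $1/p$ members. Otherwise, let $R$ be a uniformly random set of $h$ of the $3n$ vertices. Each of the $t$ members lies inside $H\cup R$ with probability at least $h/(3n)$. By Lemma \ref{lem:sample} and the remark after (\ref{eq:sigma}),
\begin{equation*}
pt\cdot\frac h{3n}\le8\rs(2h)=O(\sigma h^2).
\end{equation*}
This proves (\ref{eq:two}).

Now take $H$ to be the set of heavy vertices, so that $h\le3p|\cT|/(C\sigma n)$. With $C=6C'$, inequality (\ref{eq:two}) gives $t\le|\cT|/2$.
\end{IEEEproof}
\vspace{0.1cm}

We also use a \emph{direct query}, which discards any public set of at most $\rho^2n^2$ pairs. Every subgraph of the graph formed by these pairs has a vertex of degree at most $2\rho n$. The pairs can therefore be assigned to their ends so that each vertex receives at most $2\rho n$. Each vertex reports the status of its pairs with one bit apiece.

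The protocol has two stages. All choices below depend only on public data and are made by a fixed rule.

\emph{Stage 1: bounding the degrees.} Put $\Lambda=\lceil\rho^{-14}\rceil$. Choose a maximal family $\cT$ of live triples in which every pair lies in at most $\Lambda$ members. Let $X$ be the set of pairs that lie in exactly $\Lambda$ members. By maximality, every live triple outside $\cT$ has a pair in $X$.

If $|X|\le\rho^2n^2$, query $X$ directly and end the stage. Every pair then lies in at most $\Lambda$ live triples.

Otherwise $|\cT|\ge\rho^2n^2\Lambda/3$. Take $\Delta_1=\Delta_2=\Delta_3=\Lambda$, so that $p=\Lambda^{-3/2}$. Lemma \ref{lem:clean}, with $M=3n^2\Lambda$ and $\varepsilon=\rho^2/18$, gives an $\varepsilon$-regular family of size at least $\rho^2n^2\Lambda/6$. Since $t_x\le n\Lambda$, we may apply Theorem \ref{thm:elim} with all budgets equal to $n/\sqrt\Lambda$. This discards at least $\rho^2n^2/96$ pairs. We then choose a new $\cT$ and repeat.

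There are $3n^2$ pairs, so there are $O(\rho^{-2})$ repetitions. The longest messages of the steps of this stage have total length
\begin{equation*}
O\!\left(\rho^{-2}\cdot\frac{\lambda^2}{\rho^4}\cdot\frac n{\sqrt\Lambda}+\rho n\right)=O(\rho\lambda^2n).
\end{equation*}

\emph{Stage 2: removing the remaining triples.} Let $T$ be the current number of live triples. Initially $T\le n^2\Lambda$. While $T>\rho^2n^2$, run the following phase.

For a pair $e$, let $d(e)$ be the number of live triples containing it. Round each positive $d(e)$ up to a power of two. There are at most $\ell=O(\lambda)$ possible values. Hence, for some $(\Delta_1,\Delta_2,\Delta_3)$, the family $\cT$ of all live triples whose pairs have these rounded values has size at least $T/\ell^3$. This family is closed. Each of its pairs $e$ has weight at most $2d(e)$, so their total weight is at most $6T$.

By Lemma \ref{lem:load}, at least half of the members of $\cT$ have at most one heavy vertex. So there is a copy such that at least $|\cT|/6$ members have no heavy vertex outside it. Name that copy $W$, and renumber the sides accordingly. This does not change $p$.

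Apply Lemma \ref{lem:clean} to these members with $M=6T$ and $\varepsilon=1/(72\ell^3)$. We obtain an $\varepsilon$-regular family $\cS$ with $|\cS|\ge T/(12\ell^3)$. For $x\in U\cup V$, set $k_x=\max\{pt_x,\rho n\}$. No member of $\cS$ has a heavy vertex in $U\cup V$, and Lemma \ref{lem:sample} gives $p|\cT|\le8\rs(3n)$. Therefore
\begin{equation}\label{eq:budgets}
\max_xk_x=O(\sigma n),\qquad\sum_xk_x=O(\rho n^2).
\end{equation}

Now apply Theorem \ref{thm:elim}, for which $\sum_j\gamma_j=O(\lambda^8)$. The discarded pairs satisfy $\sum_ed(e)\ge|\cS|/32$. A triple is counted at most three times in this sum, so at least $|\cS|/96=\Omega(T/\lambda^3)$ triples cease to be live.

After $O(\lambda^3\log(\Lambda/\rho^2))=O(\lambda^4)$ phases we have $T\le\rho^2n^2$. Choose one pair from each remaining live triple and query these pairs directly. No live triple remains, so the final test is correct.

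\emph{Cost.} Summed over Stage 2, the coefficients $\gamma_j$ total $O(\lambda^{12})$. By (\ref{eq:budgets}), the whole protocol uses $O(\rho\lambda^{12}n^2)$ bits, and the longest messages of its steps have total length $O(\sigma\lambda^{12}n)$. Each player acts for three vertices, and there are $\rho^{-O(1)}$ steps. The number of rounds is thus
\begin{equation*}
O(\sigma\lambda^{12}n/b)+\rho^{-O(1)}.
\end{equation*}
For $b\le\sqrt n$ the first term dominates, by Property 1. Finally, $\sigma\lambda^{12}\le2^{O(\sqrt\lambda)}\rho$. \hfill$\blacksquare$

\begin{thebibliography}{99}

\bibitem{survey} K.~Censor-Hillel, ``Distributed subgraph finding: Progress and challenges,'' in \emph{Proc. ICALP}, 2021; updated version, arXiv:2203.06597.

\bibitem{dko} A.~Drucker, F.~Kuhn, and R.~Oshman, ``On the power of the congested clique model,'' in \emph{Proc. PODC}, 2014, pp.~367--376.

\bibitem{ry} A.~Rao and A.~Yehudayoff, ``Simplified lower bounds on the multiparty communication complexity of disjointness,'' in \emph{Proc. CCC}, 2015.

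\bibitem{cfp} P.~Crescenzi, P.~Fraigniaud, and A.~Paz, ``Trade-offs in distributed interactive proofs,'' in \emph{Proc. DISC}, 2019; arXiv:1908.03363.

\bibitem{algebraic} K.~Censor-Hillel, P.~Kaski, J.~H. Korhonen, C.~Lenzen, A.~Paz, and J.~Suomela, ``Algebraic methods in the congested clique,'' \emph{Distributed Computing}, vol.~32, 2019.

\bibitem{cpsz} Y.-J. Chang, S.~Pettie, T.~Saranurak, and H.~Zhang, ``Near-optimal distributed triangle enumeration via expander decompositions,'' \emph{J. ACM}, vol.~68, 2021.

\bibitem{as} S.~Assadi and J.~Sundaresan, ``Distributed triangle detection is hard in few rounds,'' in \emph{Proc. FOCS}, 2025; arXiv:2504.01802.

\bibitem{dw} Y.~Danieli and T.~Waizer, ``A nearly logarithmic lower bound for triangle detection in CONGEST,'' arXiv:2612.20743, 2026.

\bibitem{gkk} A.~Goel, M.~Kapralov, and S.~Khanna, ``On the communication and streaming complexity of maximum bipartite matching,'' in \emph{Proc. SODA}, 2012.

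\bibitem{bg} S.~Behnezhad and A.~Ghafari, ``Fully dynamic matching and ordered Ruzsa--Szemer\'edi graphs,'' in \emph{Proc. FOCS}, 2024.

\bibitem{abkl} S.~Assadi, S.~Behnezhad, S.~Khanna, and H.~Li, ``On regularity lemma and barriers in streaming and dynamic matching,'' in \emph{Proc. STOC}, 2023.

\bibitem{bw} N.~Bansal and R.~Williams, ``Regularity lemmas and combinatorial algorithms,'' \emph{Theory of Computing}, vol.~8, 2012.

\bibitem{clarkson} K.~L. Clarkson, ``Las Vegas algorithms for linear and integer programming when the dimension is small,'' \emph{J. ACM}, vol.~42, 1995.

\bibitem{gw} B.~G\"artner and E.~Welzl, ``A simple sampling lemma: Analysis and applications in geometric optimization,'' \emph{Discrete Comput. Geom.}, vol.~25, 2001.

\bibitem{kw} D.~J. Kleitman and K.~J. Winston, ``On the number of graphs without 4-cycles,'' \emph{Discrete Math.}, vol.~41, 1982.

\bibitem{bms} J.~Balogh, R.~Morris, and W.~Samotij, ``Independent sets in hypergraphs,'' \emph{J. Amer. Math. Soc.}, vol.~28, 2015.

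\bibitem{st} D.~Saxton and A.~Thomason, ``Hypergraph containers,'' \emph{Invent. Math.}, vol.~201, 2015.

\bibitem{rsz} I.~Z. Ruzsa and E.~Szemer\'edi, ``Triple systems with no six points carrying three triangles,'' in \emph{Combinatorics (Keszthely, 1976)}, Colloq. Math. Soc. J\'anos Bolyai, vol.~18, 1978.

\bibitem{behrend} F.~A. Behrend, ``On sets of integers which contain no three terms in arithmetical progression,'' \emph{Proc. Natl. Acad. Sci. USA}, vol.~32, 1946.

\bibitem{fox} J.~Fox, ``A new proof of the graph removal lemma,'' \emph{Ann. of Math.}, vol.~174, 2011.

\end{thebibliography}

\end{document}
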